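\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BZ{\mathbb Z}
\def\BC{\mathbb C}
\def\BE{\mathbb E}
\def\calA{\mathcal A}
\def\calD{\mathcal D}
\def\calE{\mathcal E}
\def\calU{\mathcal U}
\def\SL{\mathrm{SL}}
\def\tr{\operatorname{tr}}
\def\lk{\operatorname{lk}}
\def\Ad{\operatorname{Ad}}
\def\ve{\varepsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title{Finite covers see half of the entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The roots of the Alexander polynomial of a fibered hyperbolic 3-manifold are bounded by the
stretch factor $\lambda$ of the monodromy. McMullen showed that the roots coming from
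all finite covers may stay away from $\lambda$, and Liu showed that some of them leave
the unit circle. We prove that the supremum of their moduli is always at least
$\sqrt{\lambda}$, and that covers of degree polynomial in $1/\ve$ come within $\ve$ of this
bound. We prove the same lower bound for atoroidal automorphisms of free groups, and
a twisted version for the adjoint twisted Alexander polynomial. The main tool is
a lower bound for character sums on right-angled Artin groups, achieved by representations
of polynomial dimension.
\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}

\subsection{Motivation}

Garoufalidis and Yoon~\cite{GY} lifted the Neumann--Zagier matrices of an ideal
triangulation to an infinite cyclic cover. From the lifted matrices they extracted a
polynomial that governs the 1-loop invariants of all finite cyclic covers, and conjectured
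that it is the adjoint twisted Alexander polynomial. (See~\cite{DGY} for
fibered manifolds, and~\cite{MW} for a proof of the untwisted conjecture.) Their model is
the Alexander polynomial, which governs the homology of cyclic covers in the same way. In both
cases the growth along the cyclic covers is determined by the roots of the polynomial.

This paper asks how large these roots are. For a fibered manifold the natural
quantity to compare them with is the stretch factor of the monodromy. One manifold
gives no comparison, since a complicated monodromy can act trivially on homology. It becomes
a meaningful problem when all finite covers are allowed, and in this form it goes back to
McMullen~\cite{McM}. We show that the comparison holds with a universal exponent:
\be
\boxed{\text{The homology of finite covers detects at least half of the entropy}}
\ee

\subsection{The spectral radius and its virtual version}
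\label{sub.virtual}

Let $F$ be a compact, connected, oriented surface with $\chi(F)<0$ and let $f$ be an
orientation-preserving homeomorphism of $F$. We write $\lambda(f)$ for the largest stretch
factor of a pseudo-Anosov piece of $f$, and set $\lambda(f)=1$ if there is none. Thus
$\log\lambda(f)$ is the least entropy in the isotopy class of $f$.
The \emph{virtual homological spectral radius} of $f$ is
\be
r(f)=\sup\,\{\,|\mu| \;:\; \mu \text{ is an eigenvalue of } f'_* \text{ on } H_1(F';\BC)\,\},
\ee
where $F'$ ranges over the finite covers of $F$ and $f'$ over the lifts of $f$.

The inequality $r(f)\le\lambda(f)$ is classical~\cite{FLP}. McMullen~\cite{McM} proved
that it is strict for a pseudo-Anosov map whose foliations have an interior
singularity with an odd number of prongs, and he asked whether $r(f)>1$ for all
pseudo-Anosov maps. This was proved by Hadari~\cite{Had} for surfaces with boundary and by
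Liu~\cite{Liu} in general. These results are qualitative, and to our knowledge no general lower
bound for $r(f)$ in terms of $\lambda(f)$ was known. Our main theorem gives one.

\begin{theorem}
\label{thm.main}
For every $f$ we have
\be
\label{eq.main}
\lambda(f)^{1/2}\;\le\; r(f)\;\le\;\lambda(f).
\ee
\end{theorem}

The proof does not use the theorems of Hadari and Liu, and it applies to free groups as well.
For an automorphism $\varphi$ of a finitely generated free group, let $\lambda(\varphi)$ be
its exponential growth rate. Define $r(\varphi)$ as above, using the finite
covers of a graph on which $\varphi$ is realized. Recall that $\varphi$ is \emph{atoroidal}
if it has no nontrivial periodic conjugacy class. Hadari~\cite{Had} proved that $r(\varphi)>1$ when
$\varphi$ is fully irreducible.

\begin{theorem}
\label{thm.free}
For every atoroidal automorphism $\varphi$ of a free group of finite rank we have
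$\lambda(\varphi)^{1/2}\le r(\varphi)\le\lambda(\varphi)$.
\end{theorem}

\subsection{The Alexander polynomial and its twisted version}

Suppose now that $f$ is pseudo-Anosov, and let $M$ be its mapping torus, whose interior is a hyperbolic
3-manifold. A finite cover $M'\to M$ inherits a fibration over the circle, with a possibly
disconnected fiber $F'$ and monodromy $f'$. Up to the usual units, its Alexander polynomial and
its adjoint twisted Alexander polynomial are
\be
\Delta(M',t)=\det\big(t-f'_*\,|\,H_1(F';\BC)\big),\qquad
\tau(M',t)=\det\big(t-f'_*\,|\,H_1(F';\Ad)\big),
\ee
where $\Ad:\pi_1(M)\to\SL_3(\BC)$ is the adjoint of the holonomy. The twisted counterpart of
$\lambda(f)^{1/2}$ involves the hyperbolic metric. We define
\be
\kappa(f)=\limsup_{n\to\infty}\Big(\sum_{\gamma}e^{2\ell(\gamma)}\Big)^{1/2n}
\;\ge\;\lambda(f)^{1/2}.
\ee
Here $\gamma$ runs over the closed orbits of period $n$, primitive or not, of the suspension flow in the interior
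of $M$, and $\ell(\gamma)$ is the length of the geodesic homotopic to $\gamma$.

The next theorem bounds the roots of both polynomials, together with the degree of the cover.

\begin{theorem}
\label{thm.roots}
There is a constant $C$, depending on $f$, such that for every $n\ge C$ there are connected covers $M'$ and
$M''$ of $M$ of degree at most $n^C$ with the following properties.
\begin{itemize}
\item[(a)] $\Delta(M',t)$ has a root of modulus at least $n^{-C/n}\,\lambda(f)^{1/2}$.
\item[(b)] $\tau(M'',t)$ has a root of modulus at least $n^{-C/n}\,\kappa(f)$.
\end{itemize}
\end{theorem}

Let $M'^{(k)}$ be the pull-back to $M'$ of the $k$-fold cyclic cover of $M$. The order of the
torsion of $H_1(M'^{(k)};\BZ)$ grows at the rate given by the Mahler measure of
$\Delta(M',t)$; see~\cite{SW}. This polynomial is monic, so its Mahler measure is at least the modulus of any root. Part (a)
therefore has the following consequence.

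\begin{corollary}
For every $\ve>0$ there is a finite cover $M'$ of $M$ with
\[
\lim_{k\to\infty}\frac1k\log\big|\mathrm{tor}\,H_1(M'^{(k)};\BZ)\big|
\;\ge\;\Big(\frac12-\ve\Big)\log\lambda(f).
\]
\end{corollary}

\subsection{Character sums}
\label{sub.char}

The exponent $1/2$ has a simple source. The Lefschetz number of $f^n$ twisted by a
representation $\beta$ is a signed sum of about $\lambda^n$ values of the character
$\chi_\beta$. If the cancellation is no more than in a random sum, it has size $\lambda^{n/2}$.
This yields a large eigenvalue only if $\dim\beta$ is subexponential in $n$. The difficulty is that
the standard arguments for conjugacy separability need representations of exponential dimension to
separate all the terms. Our key result is that polynomial dimension suffices for the lower
bound on the sum.

Let $G$ be a right-angled Artin group with a finite, nonempty generating set $V$. Two distinct
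generators are \emph{adjacent} if they commute. A word is \emph{cyclically reduced} if it has no
cyclic subword $v^{\pm1}uv^{\mp1}$ in which every letter of $u$ is adjacent to $v$. Every conjugacy
class is represented by such a word, which is unique up to rotations and swaps of
commuting neighbors~\cite{Ser}. This defines the \emph{length} of a class, and its \emph{support}, the set of generators that occur in the word. By the support of an element we mean
that of its class. A class is \emph{full} if its support is $V$.

We say that a representation of a group has \emph{level at most $D$} if it is contained in a
permutation representation on at most $D$ points.

\begin{theorem}
\label{thm.char}
There is a constant $C$, depending on $G$, with the following property. For every $L\ge2$ and every complex
function $c$ on the conjugacy classes of length at most $L$, there is a
representation $\beta$ of $G$ of level at most $L^C$ such that
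\be
\Big|\sum_\gamma c(\gamma)\chi_\beta(\gamma)\Big|
\;\ge\;\frac1C\Big(\sum_{\gamma\ \mathrm{full}}|c(\gamma)|^2\Big)^{1/2}.
\ee
\end{theorem}

Several ingredients come from earlier work. Liu's proof~\cite{Liu} also combines twisted
Lefschetz numbers with virtual specialness. Our random representations are a monomial variant of
the tensor models in~\cite{CC,MT,CSH}, and we compute their moments by counting graphs as
in~\cite{LP}. Chen, Garza-Vargas, Tropp and van Handel~\cite{CGTV} introduced the use of Markov's
inequality for polynomials in $1/N$, in order to prove upper bounds for norms of random matrices. We use it to
prove a lower bound: a second moment that is large at $N=\infty$ is already large at a polynomial
value of $N$. Averaging trace formulas to bound spectra from below is familiar in the theory
of resonances; see~\cite{Naud}. Finally, Lemma~\ref{lem.embed} uses the retraction-invariant
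subgroups of Minasyan~\cite{Min}.

\begin{remark}
We do not determine $r(f)$ itself, and we do not know whether $1/2$ is the best universal exponent
in~\eqref{eq.main}. By McMullen's theorem it cannot be replaced by $1$.
\end{remark}

\section{Proofs: character sums}
\label{sec.char}

In this section we prove Theorem~\ref{thm.char}. Let $\calA$ be the collection of the sets $\{v\}$
for $v\in V$ and of the pairs $\{v,x\}$ of distinct non-adjacent generators. Put $K=|V|+1$.
We begin with a criterion for conjugacy.

\begin{lemma}
\label{lem.order}
Let $w=u^K$, where the word $u$ involves every generator, and let $w'$ be another word. Suppose that there is a
bijection between the positions of $w$ and those of $w'$ that preserves letters and exponents. Suppose also that, for
every $a\in\calA$, it preserves the cyclic order of the positions whose letter is in $a$.
Then $w$ and $w'$ are conjugate in $G$.
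\end{lemma}

\begin{proof}
Extend both words periodically to bi-infinite words, and let $s$ be the shift by one period.
For each $a\in\calA$, the bijection lifts to an order-preserving bijection $h_a$ between the
occurrences of the letters of $a$ in the two words. It commutes with $s$ and is unique up to a power of $s$.
Fix the lifts $h_v=h_{\{v\}}$. For $a=\{v,x\}$, normalize $h_a$ to agree with $h_v$ on the occurrences of $v$. It
then agrees with $s^{k(v,x)}h_x$ on those of $x$, for an integer $k(v,x)=-k(x,v)$. Thus, for
occurrences $e$ of $v$ and $e'$ of $x$,
\be
\label{eq.order}
e<e' \quad\Longleftrightarrow\quad h_v(e)<s^{k(v,x)}h_x(e').
\ee

Let $v_0,v_1,\dots,v_j=v_0$ be a simple cycle in the non-adjacency graph, and let $k$ be the sum
of the $k(v_{i-1},v_i)$. Since $j+1\le K$, we can choose occurrences $e_i$ of $v_i$ in
consecutive copies of $u$ so that $e_0<e_1<\dots<e_j<se_0$. By~\eqref{eq.order},
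\[
h_{v_0}(e_0)<s^{k}h_{v_0}(e_j)<s^{k+1}h_{v_0}(e_0),
\]
so $k\ge0$. Reversing the cycle gives $k=0$. Hence we can adjust the $h_v$ by powers of $s$ so
that all $k(v,x)$ vanish. They then combine to a bijection that commutes with $s$ and preserves
the order of any two positions with equal or non-adjacent letters.

Identify the positions of the two infinite words by this bijection. A finite set $P$ of positions spells the
same element $[P]\in G$ in both orders. Let $I$ be an initial segment in the first order and
$I'\supset I$ an initial segment in the second, each ending at the end of a period. Reading $sI'\setminus I$
in the two orders gives $w\,[I'\setminus I]=[I'\setminus I]\,w'$.
\end{proof}

\begin{proof}(of Theorem~\ref{thm.char})
For each class $\gamma$ of length at most $L$ choose a cyclically reduced word, and let $w_\gamma$ be
its $K$-th power. The words $w_\gamma$ are cyclically reduced and have length at most $l=KL$. They are
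pairwise non-conjugate, because $G$ is bi-orderable~\cite{DT} and so has unique roots.

\smallskip
\emph{Step 1: a random representation.}
For an integer $N\ge2l$, let $\Omega=\{1,\dots,N\}^{\calA}$. Let $\calA_v$ consist of the members of
$\calA$ that contain $v$, and put $d_v=|\calA_v|$ and $\Omega_v=\{1,\dots,N\}^{\calA_v}$. Choose independently a
uniform permutation $g_v$ of $\Omega_v$ for each $v$, and a uniform $(2l+1)$-st root of unity
$z_{v,\xi}$ for each $v$ and each $\xi\in\Omega_v$.

Let $\sigma(v)$ be the monomial matrix, acting on row vectors indexed by $\Omega$, which
replaces the $\calA_v$-coordinates $\xi$ by $g_v(\xi)$, fixes the other coordinates, and multiplies
by $z_{v,\xi}$. If $v$ and $x$ are adjacent then $\calA_v\cap\calA_x=\emptyset$, so $\sigma$ is a
representation of $G$. We study
\[
\Theta=\sum_\gamma c(\gamma)\tr\sigma(w_\gamma).
\]

A \emph{trajectory} of a word $w=v_1^{\epsilon_1}\cdots v_j^{\epsilon_j}$, where $\epsilon_i=\pm1$, is a sequence
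$\omega_0,\dots,\omega_j=\omega_0$ in $\Omega$ such that $\omega_{i-1}$ and $\omega_i$ agree outside
$\calA_{v_i}$. Its $i$-th step \emph{uses the arc} $(v_i,\xi,\eta)$, where $(\xi,\eta)$ is the
restriction of $(\omega_{i-1},\omega_i)$ to $\calA_{v_i}$ if $\epsilon_i=1$, and that of
$(\omega_i,\omega_{i-1})$ if $\epsilon_i=-1$. The trajectory is \emph{realized} if $g_v(\xi)=\eta$ for
all its arcs. Its \emph{mode} is the vector $m=(m_{v,\xi})$, where $m_{v,\xi}$ is the sum of the $\epsilon_i$ over the steps
using an arc $(v,\xi,\cdot)$. Then $\tr\sigma(w)$ is the sum of the monomials $z^m$ over the
realized trajectories of $w$.

Write $\Theta=\sum_m\Theta_mz^m$, where $\Theta_m$ depends only on the permutations. Call a mode \emph{admissible} if its entries lie in
$\{0,\pm1\}$ and for every $v$ some $m_{v,\xi}$ is nonzero. Since all entries of all modes lie in $[-l,l]$, the
monomials $z^m$ are orthonormal. Therefore
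\be
\label{eq.EN}
\BE|\Theta|^2\;\ge\;\calE(N):=\BE\sum_{m\ \mathrm{admissible}}|\Theta_m|^2\;\ge\;0.
\ee

\smallskip
\emph{Step 2: the graph expansion.}
Expand $\calE(N)$ as a sum over pairs $(\gamma,\gamma')$ and pairs of trajectories of
$w_\gamma$ and $w_{\gamma'}$ with the same admissible mode. A pair of trajectories can be realized only if, for each $v$, its
$v$-arcs form the graph of a partial bijection of $\Omega_v$. We keep only such pairs. If there are $e_v$ distinct $v$-arcs,
the pair is realized with probability $\prod_v1/(N^{d_v})_{e_v}$, where
$(X)_j=X(X-1)\cdots(X-j+1)$.

For $a\in\calA$, define a graph $Y_a$ as follows. Its vertices are the values of the $a$-coordinate along the two
trajectories. It has one edge, from $\xi_a$ to $\eta_a$, for each arc $(v,\xi,\eta)$ of the pair with $v\in a$.
Each trajectory traces a closed path in $Y_a$, and these two paths cover $Y_a$. They define the same
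1-cycle, which has a nonzero coefficient on some $v$-arc for each $v\in a$. Hence $Y_a$ is connected
and $\chi(Y_a)\le0$.

A \emph{pattern} is a pair of trajectories up to permutations of $\{1,\dots,N\}$, applied separately in each
coordinate. Let $y_a\le2l$ be the number of vertices of $Y_a$. The set of patterns does not
depend on $N\ge 2l$, and each pattern contributes $c(\gamma)\overline{c(\gamma')}$ times
\be
\label{eq.term}
\frac{\prod_a(N)_{y_a}}{\prod_v(N^{d_v})_{e_v}}
=x^{-\sum_a\chi(Y_a)}\,
\frac{\prod_a\prod_{j<y_a}(1-jx)}{\prod_v\prod_{j<e_v}(1-jx^{d_v})},
\qquad x=\frac1N .
\ee
Here we used that the $Y_a$ have $\sum_vd_ve_v$ edges in total. Each $Y_a$ has at most $2l$ edges, and
$\sum_vd_v\le2|\calA|$. It follows that
\be
\label{eq.P}
P(x):=\calE(1/x)\prod_v\prod_{0\le j<2l}(1-jx^{d_v})
\ee
is a polynomial of degree at most $\delta=8l|\calA|$. Moreover, $0\le P(1/N)\le\calE(N)$ for
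$N\ge2l$.

\smallskip
\emph{Step 3: the value at $N=\infty$.}
We claim that
\be
\label{eq.P0}
P(0)\ge\sum_{\gamma\ \mathrm{full}}|c(\gamma)|^2 .
\ee
By~\eqref{eq.term}, $P(0)$ is the sum of $c(\gamma)\overline{c(\gamma')}$ over the patterns with
$\chi(Y_a)=0$ for all $a$. Consider such a pattern. Each $Y_a$ contains exactly one simple cycle, and
that cycle contains a $v$-arc for each $v\in a$.

A \emph{fold} in one of the trajectories is a cyclic subword $v^{\pm1}uv^{\mp1}$, with no $v$ in
$u$, whose first and last steps use the same arc. We show that there are no folds. Otherwise take one with $u$
as short as possible. The word is cyclically reduced, so $u$ contains a letter $x$ that is not adjacent to
$v$. During $u$ the trajectory traces a nonconstant closed path in $Y_{\{v,x\}}$ which uses only
$x$-arcs. These arcs form a forest, because the only cycle contains a $v$-arc. So the path backtracks,
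and this gives a shorter fold inside $u$, a contradiction.

Consequently each trajectory traces a closed path without cyclic backtracking in $Y_{\{v\}}$. Such a path
winds around the cycle, and it does so once because the mode is admissible. Thus each trajectory uses
every arc of the pattern exactly once, with the exponent prescribed by the common mode. Every edge of $Y_a$ then has a nonzero
coefficient in a 1-cycle, so $Y_a$ is a circle, and the two trajectories go around it once in the same
direction. Matching the steps that use the same arc gives a bijection as in Lemma~\ref{lem.order}.
Hence $w_\gamma$ and $w_{\gamma'}$ are conjugate, and $\gamma=\gamma'$.

So each of these patterns contributes a term $|c(\gamma)|^2$. It remains to exhibit one for each full class
$\gamma$. Take a trajectory of $w_\gamma$ in which, for every $a$, the $a$-coordinate takes a different value on
each of the cyclic intervals between consecutive steps with letters in $a$. Suppose that two $v$-steps use arcs with the same
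source or the same target. The $\{v\}$-coordinate shows that they bound a subword
$v^{\pm1}uv^{\mp1}$ with no $v$ in $u$. The $\{v,x\}$-coordinates then show that every letter of $u$ is
adjacent to $v$, which is impossible. Hence the arcs are distinct and form partial bijections, the mode is
admissible, and each $Y_a$ is a circle. Two copies of this trajectory form the required pattern, and
\eqref{eq.P0} follows.

\smallskip
\emph{Step 4: from $N=\infty$ to a polynomial value of $N$.}
Put $N_0=4\delta^2$, and let $\|\cdot\|$ be the supremum norm on $[0,1/N_0]$. Markov's inequality for
polynomials gives $\|P'\|\le2\delta^2N_0\|P\|$. Every point of the interval is within $1/N_0^2$ of a
point $1/N$ with $N_0\le N\le N_0^2$. Therefore
\[
\|P\|\le\max_{N_0\le N\le N_0^2}P(1/N)+\tfrac12\|P\| ,
\]
and some $N$ in this range has $P(1/N)\ge P(0)/2$. By~\eqref{eq.EN} and~\eqref{eq.P0}, for this $N$
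there is a choice of $\sigma$ with
\[
|\Theta|^2\ge\tfrac12\sum_{\gamma\ \mathrm{full}}|c(\gamma)|^2 .
\]

Finally, the cyclic shift of the tensor factors commutes with $\sigma^{\otimes K}$. Let $\beta_\zeta$ be its
eigenspace for the $K$-th root of unity $\zeta$. Then
$\tr\sigma(\gamma^K)=\sum_\zeta\zeta\,\chi_{\beta_\zeta}(\gamma)$, so one of the $\beta_\zeta$ satisfies
$|\sum_\gamma c(\gamma)\chi_{\beta_\zeta}(\gamma)|\ge|\Theta|/K$. The representation
$\sigma^{\otimes K}$ is monomial and its nonzero entries are $(2l+1)$-st roots of unity. Hence it has level at most
$(2l+1)N^{K|\calA|}$, which is at most $L^C$ for a suitable $C$.
\end{proof}

\section{Examples}
\label{sec.ex}

In this section we illustrate the random representation in two small cases.

\subsection{The group $\BZ$}

Here $V=\{v\}$ and $K=2$, and $\sigma(v)$ is a random monomial matrix of size $N$. A realized trajectory
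of $v^k$ has an admissible mode exactly when it runs once around a cycle of $g_v$ of length $|k|$.
Each such cycle carries $|k|$ trajectories, and the expected number of such cycles is $1/|k|$. Hence
\[
\calE(N)=\sum_{j\ne0}2|j|\,|c(v^j)|^2
\]
for all $N\ge2l$. In this case there is no dependence on $N$, and Step 4 has nothing to do.

\subsection{The group $\BZ^2*\BZ^2$}

Let $v_1,v_3$ generate one free factor and $v_2,v_4$ the other. The words $v_1v_2v_3v_4$ and
$v_1v_4v_3v_2$ are full and are not conjugate. Each coordinate of $\Omega$ is changed by at most two of the
four steps, so the trajectories of the two words correspond to each other, arc for arc. Thus
\[
\tr\sigma(v_1v_2v_3v_4)=\tr\sigma(v_1v_4v_3v_2)
\]
for every choice of $\sigma$. This is the reason for passing to $K$-th powers in the proof.

\section{Proofs: virtual spectral radius}
\label{sec.virtual}

In this section we prove Theorems~\ref{thm.main}, \ref{thm.free} and~\ref{thm.roots}. We use the
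following results on special groups.
\begin{itemize}
\item The fundamental group of a finite-volume hyperbolic 3-manifold is virtually compact
special~\cite{Agol,Wise}.
\item The mapping torus of an atoroidal automorphism of a free group of finite rank is hyperbolic~\cite{Bri},
acts geometrically on a CAT(0) cube complex~\cite{HaW}, and hence is virtually compact
special~\cite{Agol}.
\item A virtually compact special group has a finite-index subgroup that is a retract of a
finite-index subgroup of a finitely generated right-angled Artin group~\cite{HW}.
\end{itemize}

For $U\subset V$, let $G_U$ be the subgroup generated by $U$ and let $r_U:G\to G_U$ be the retraction that
kills the other generators. We write $\lk v$ for the set of generators adjacent to $v$.

The terms of a Lefschetz number have signs, so different conjugacy classes must not be merged
when we pass to a right-angled Artin group. The first lemma takes care of this.

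\begin{lemma}
\label{lem.embed}
Let $\Gamma$ be virtually compact special. There are a finite-index normal subgroup $\Gamma_1$ and a
homomorphism $\iota$ from $\Gamma_1$ to a finitely generated right-angled Artin group, such that two elements with
conjugate images are conjugate in $\Gamma$.
\end{lemma}

\begin{proof}
Let $\Gamma_0\le\Gamma$ be of finite index and a retract of a finite-index subgroup $G_1$ of a
right-angled Artin group $G$. Choose a finite-index normal subgroup $G_0$ of $G$ inside $G_1$, and put
$G_2=\bigcap_{U\subset V}r_U^{-1}(G_0)$. Since $r_Ur_{U'}=r_{U\cap U'}$, every $r_U$ descends to a retraction of the finite
group $Q=G/G_2$. The images $Q_U$ of these retractions therefore satisfy $Q_U\cap Q_{U'}=Q_{U\cap U'}$.

Let $G'$ be the right-angled Artin group generated by the pairs $(v,qQ_{\lk v})$, for $v\in V$ and $q\in Q$,
where two pairs are adjacent when their first entries are. Label the edge from $q$ to $qv$ of the Cayley graph of $Q$ by
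$(v,qQ_{\lk v})$. Let $\iota_q(w)$ be the word of labels read along the path that starts at $q$ and spells $w$.
Opposite sides of a commutation square have the same label. Hence $\iota=\iota_1$ defines a homomorphism
$G_2\to G'$.

Suppose that $g,g'\in G_2$ have conjugate images. Write $g=hwh^{-1}$ and $g'=h'w'h'^{-1}$ with $w,w'$
cyclically reduced, and let $q,q'\in Q$ be the images of $h,h'$. The words $\iota_q(w)$ and $\iota_{q'}(w')$
are cyclically reduced and conjugate, so they differ by rotations and swaps. Perform these moves on $w$,
changing $h$ accordingly. We may then assume that $\iota_q(w)$ and $\iota_{q'}(w')$ are the same word, and in particular that $w=w'$.

Put $k=q^{-1}q'$. If $v^{\pm1}$ is the first letter of $w$, the equality of the first labels says that
$k\in Q_{\lk v}$. In particular $k$ commutes with $v$, so after this letter the two paths again differ
by $k$. By induction, $k\in Q_{\lk v}$ for every letter $v$ of $w$. Thus $k$ is the image of some $z\in G_U$,
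where $U$ is the intersection of these links. The element $z$ commutes with $w$, so $h'z^{-1}h^{-1}$
conjugates $g$ to $g'$, and this conjugator lies in $G_2$.

If $g,g'\in\Gamma_0\cap G_2$, we can apply the retraction $G_1\to\Gamma_0$ to the conjugator. Hence we may take
$\Gamma_1$ to be the normal core of $\Gamma_0\cap G_2$ in $\Gamma$.
\end{proof}

The second lemma gives a homological test for the support of an element.

\begin{lemma}
\label{lem.support}
Let $g$ be an element of a right-angled Artin group $G$, with support $S$. There are a finite-index subgroup $G_*$ and
homomorphisms $\psi_v:G_*\to\BZ$, for $v\in S$, with the following properties. The map $\psi_v$ is nonzero on the nontrivial
powers of $g$ that lie in $G_*$, and it vanishes on all elements of $G_*$ whose support omits $v$.
\end{lemma}

\begin{proof}
Fix $v\in S$. The group $G$ is the HNN extension of $G_{V\setminus v}$ whose stable letter $v$ centralizes
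$G_{\lk v}$. Take a cyclically reduced word for $g$. In each cyclic subword $v^{\pm1}uv^{\mp1}$ with no
$v$ in $u$, the element $u$ lies outside $G_{\lk v}$. This subgroup is a retract of a residually finite group and so is separable. Hence there is a
finite quotient $Q$ of $G_{V\setminus v}$ in which all these elements $u$ remain outside the image of $G_{\lk v}$.

The corresponding HNN extension of $Q$ is a virtually free quotient of $G$. In it, $g$ has infinite order by Britton's
lemma, while the elements whose support omits $v$ have finite order. By M.~Hall's theorem, some
finite-index subgroup of this quotient retracts onto the cyclic group generated by a nontrivial power of the image of $g$. This defines
$\psi_v$ on a finite-index subgroup of $G$. Let $G_*$ be the intersection of these subgroups.
\end{proof}

We now transfer Theorem~\ref{thm.char} to sums over periodic orbits. Let $\calD$ be a finite, strongly connected
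directed graph whose adjacency matrix has spectral radius $\lambda>1$. All paths are directed, and a closed path has
a marked starting point. Label the edges by elements of a group $\Gamma$, and write $\theta(y)$ for the product of the labels along a path
$y$. The labels also define a homomorphism $\theta:\pi_1(\calD)\to\Gamma$. Given $\rho:\Gamma\to\SL_d(\BC)$, put
\[
Z_n=\sum_{|y|=n}\|\rho\theta(y)\|^2,\qquad \kappa_\rho=\lim_{n\to\infty}Z_n^{1/2n},
\]
where $\|\cdot\|$ is now the operator norm. The sequence $Z_n$ is submultiplicative, so the limit exists and
$Z_n\ge\kappa_\rho^{2n}$. We have $\kappa_\rho\ge\lambda^{1/2}$, with equality if $\rho$ is trivial.

\begin{proposition}
\label{prop.orbit}
Let $\Gamma$ be virtually compact special, and let $c_1,c_2,\dots$ be functions on its conjugacy classes. Assume
that the following hold for some constant $B$ and all $m$.
\begin{itemize}
\item[(i)] The restriction of $\rho\theta$ to each finite-index subgroup of $\pi_1(\calD)$ is irreducible.
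\item[(ii)] Each conjugacy class contains $\theta(p)$ for at most $Bm$ closed paths $p$ of length $m$.
\item[(iii)] The function $c_m$ is supported on classes of word length at most $Bm$. Apart from at most $B$
\emph{exceptional} classes, it is supported on the classes of the $\theta(p)$ with $p$ closed of length $m$, and satisfies
$|c_m(\theta(p))|\ge|\tr\rho\theta(p)|$.
\end{itemize}
Then there is a constant $C$ such that for every $n\ge C$ there are an integer $m\in[n,n+C\log n]$ and a
representation $\beta$ of $\Gamma$ of level at most $n^C$ with
\be
\label{eq.orbit}
\Big|\sum_\gamma c_m(\gamma)\chi_\beta(\gamma)\Big|\ge n^{-C}\kappa_\rho^{\,n}.
\ee
\end{proposition}

\begin{proof}
Take $\iota:\Gamma_1\to G$ as in Lemma~\ref{lem.embed}. Below, $C$ denotes constants that do not depend on $n$, and ``bounded'' means independently of $n$.

\smallskip
\emph{Step 1: the choice of a support.}
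Consider the supports of the elements $\iota(\gamma)$, where $\gamma\in\Gamma_1$ is conjugate in $\Gamma$ to $\theta(p)$
for some closed path $p$. Let $S$ be maximal among them under inclusion. It is nonempty. Indeed, exponentially many closed paths
have $\theta(p)\in\Gamma_1$, and by (ii) they cannot all have $\theta(p)=1$.

Conjugating all labels by one element of $\Gamma$, we may assume that $S$ is the support of $\iota\theta(b)$ for
a closed path $b$. We use the starting point of $b$ as the base point. Apply Lemma~\ref{lem.support} to $\iota\theta(b)$,
and let $H\le\pi_1(\calD)$ be the finite-index subgroup $(\iota\theta)^{-1}(G_*)$. Replace $b$ by a positive power that lies in
$H$, and regard the $\psi_v$ as homomorphisms on $H$. Then $\psi_v(b)\ne0$ for all $v\in S$.

The cover of $\calD$ corresponding to $H$ is finite and strongly connected. Hence the monoid $H^+$ of closed paths at its base point
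generates $H$. If $p\in H^+$ and $\psi_v(p)\ne0$ for all $v\in S$, then the support of $\iota\theta(p)$ contains $S$. By maximality it
equals $S$.

The linear span of $\rho\theta(H^+)$ is a matrix algebra, so it contains the inverses of its invertible elements. By (i) and Burnside's theorem
it consists of all $d\times d$ matrices. Thus there is a finite set $\calU\subset H^+$ with
\be
\label{eq.burnside}
\max_{u\in\calU}|\tr(X\rho\theta(u))|\ge\|X\|/C\qquad\text{for all matrices }X .
\ee

\smallskip
\emph{Step 2: many good paths.}
Let $p\in H^+$ have length $m$, and suppose that $\iota\theta(p)$ has support $S$. We call $p$ \emph{good} if the class of $\theta(p)$ is not exceptional for $c_m$,
and $\iota\theta(p)$ is not conjugate to $r_S\iota(\gamma)$ for any $\gamma\in\Gamma_1$ in an exceptional class of $c_m$. By
Lemma~\ref{lem.embed}, these two conditions exclude a bounded number of classes of $\Gamma$. By (ii), they exclude at most
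$Cm$ paths of length $m$.

Since $\lambda>1$, we can fix $n^2$ distinct elements $x\in H^+$ of a common length at most $C\log n$. Let $y$ be a path of length $n$
in $\calD$. Lift it to the cover, and extend it at both ends by paths of bounded length to an element $y^\circ\in H^+$.
For each $x$ consider the paths
\[
p=y^\circ\,x\,b^j\,u,\qquad 0\le j\le|\calU||S|,\quad u\in\calU .
\]
For given $u$ and $v$, at most one value of $j$ has $\psi_v(p)=0$. So we can choose $j$ such that $\iota\theta(p)$ has support
$S$ for every $u$. By~\eqref{eq.burnside}, we can then choose $u$ such that
\be
\label{eq.trace}
|\tr\rho\theta(p)|\ge n^{-C}\|\rho\theta(y)\| .
\ee
Different choices of $x$ give different paths, and their lengths take a bounded number of values. At most $Cn$ of these $n^2$ paths fail to be good. Hence, for large
$n$, every $y$ gives a good path $p(y)$ that satisfies~\eqref{eq.trace}.

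The path $y$ is a subpath of $p(y)$ which starts at a
bounded position, so each $p$ arises from a bounded number of $y$. By the pigeonhole principle there is a length $m\in[n,n+C\log n]$ with
\be
\label{eq.good}
\sum_{p\ \mathrm{good},\ |p|=m}|\tr\rho\theta(p)|^2\ge n^{-C}Z_n\ge n^{-C}\kappa_\rho^{2n}.
\ee

\smallskip
\emph{Step 3: induction of characters.}
Define a function $\bar c$ on the conjugacy classes of $G_S$ as follows. For each class of $\Gamma$ contained in $\Gamma_1$ choose a representative
$\gamma$. For each coset $g\Gamma_1$ of $\Gamma$, add $c_m(\gamma)$ to the value of $\bar c$ at the class of
$r_S\iota(g^{-1}\gamma g)$. By (iii), $\bar c$ is supported on classes of length at most $Cn$. Let $\beta_0$ be a
representation of $G_S$, and let $\beta$ be the representation of $\Gamma$ induced from $\beta_0r_S\iota$. The formula for induced characters gives
\be
\label{eq.induce}
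\sum_\gamma c_m(\gamma)\chi_\beta(\gamma)=\sum_{\bar\gamma}\bar c(\bar\gamma)\chi_{\beta_0}(\bar\gamma).
\ee

Let $p$ be good of length $m$, and let $\bar\gamma$ be the class of $r_S\iota\theta(p)$, which is full in $G_S$. Suppose that $(\gamma,g)$ makes a
nonzero contribution to $\bar c(\bar\gamma)$. Then $\gamma$ is not exceptional, because $p$ is good, so $\gamma$ is conjugate to some $\theta(p')$. The support of
$\iota(g^{-1}\gamma g)$ contains $S$, hence equals $S$ by maximality. Therefore $r_S$ does not change its conjugacy class in $G$.
By Lemma~\ref{lem.embed}, $\gamma$ is conjugate to $\theta(p)$.

It follows that $\bar c(\bar\gamma)$ is a positive integer multiple of $c_m(\theta(p))$, and so
$|\bar c(\bar\gamma)|\ge|\tr\rho\theta(p)|$. By (ii), each $\bar\gamma$ comes from at most $Bm$ good paths. Together
with~\eqref{eq.good}, this gives
\[
\sum_{\bar\gamma\ \mathrm{full}}|\bar c(\bar\gamma)|^2\ge n^{-C}\kappa_\rho^{2n}.
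\]
Now apply Theorem~\ref{thm.char} to $G_S$ and $\bar c$, and use~\eqref{eq.induce}. Induction multiplies the level by
at most $[\Gamma:\Gamma_1]$, so~\eqref{eq.orbit} follows.
\end{proof}

\begin{proof}(of Theorem~\ref{thm.roots})
Let $\Gamma=\pi_1(M)$. Let $\rho$ be the trivial representation for (a), and $\Ad$ for (b). A
fixed point class of $f^m$ determines a conjugacy class of $\Gamma$, namely that of the closed orbit of period $m$ through any of its points. Let
$c_m(\gamma)$ be $\tr\rho(\gamma)$ times the sum of the indices of the fixed point classes of $f^m$ that determine $\gamma$. For any
finite-dimensional representation $\beta$ of $\Gamma$, the twisted Lefschetz formula~\cite{Jiang} reads
\be
\label{eq.lef}
\sum_i(-1)^i\tr\big(f_*^m\,|\,H_i(F;\rho\otimes\beta)\big)=\sum_\gamma c_m(\gamma)\chi_\beta(\gamma).
\ee

We recall some standard facts on pseudo-Anosov maps~\cite{FLP,JG}. Each interior fixed point of $f^m$ is alone in its
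fixed point class, and it has index $\pm1$ unless it is singular. The index is constant along orbits. Distinct interior closed orbits are not freely homotopic, and none of them is
peripheral. The transition graph $\calD$ of a Markov partition is strongly connected and has spectral radius $\lambda(f)$.
Its closed paths of length $m$ code fixed points of $f^m$. This coding is a bijection after we remove a bounded number of paths and the fixed
points on the sides of the rectangles or on $\partial F$. The latter belong to a bounded number of fixed point classes.

A map $\calD\to M$ that follows the flow provides labels $\theta$ such that
$\theta(p)$ represents the closed orbit coded by $p$. The facts above give conditions (ii) and (iii) of Proposition~\ref{prop.orbit}.

Condition (i) is trivial in case (a). In case (b), the image of a finite-index subgroup of $\pi_1(\calD)$ contains conjugates of
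multiples of infinitely many primitive interior closed orbits. It is therefore a non-elementary Kleinian group, and $\Ad$ is irreducible on it.

In case (a) we have $\kappa_\rho=\lambda(f)^{1/2}$. In case (b) we have $\kappa_\rho\ge\kappa(f)$, for the following reason. The inequality
$\|\Ad(\gamma)\|\ge e^{\ell(\gamma)}$ bounds the contribution of the coded orbits to $\kappa(f)$. The remaining interior closed orbits are multiples of finitely many primitive ones. Each of these has a
multiple that is coded, so its contribution also grows at a rate of at most $\kappa_\rho$.

Take $m$ and $\beta$ from Proposition~\ref{prop.orbit}. The homology groups in~\eqref{eq.lef} have dimension at most $n^C$. Hence $f_*$
has an eigenvalue $\mu$ on one of them with $|\mu|^m\ge n^{-C}\kappa_\rho^n$. Since $m\le n+C\log n$, after increasing $C$ we get
\be
\label{eq.mu}
|\mu|\ge n^{-C/n}\kappa_\rho .
\ee
The permutation representation containing $\beta$ defines a cover of $M$ of degree at most $n^C$, with fiber $F'$. The group $H_i(F;\rho\otimes\beta)$ is an invariant
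summand of $H_i(F';\rho)$.

In case (a), the eigenvalues on $H_0$ and $H_2$ are roots of unity, while $|\mu|>1$ for large $n$. In case (b), $H_0$ and
$H_2$ vanish, because $\Ad$ is irreducible on the fundamental group of each component of $F'$. So $\mu$ is an eigenvalue on $H_1(F';\rho)$. We finish by
passing to a component of the cover on which it occurs.
\end{proof}

\begin{proof}(of Theorem~\ref{thm.main})
The upper bound is classical, so we prove the lower bound. We first check that disconnected covers and powers of $f$ cause no difficulty.
Suppose that a lift $g$ of $f^k$ to a connected finite cover $F_1$ has an eigenvalue $\mu$ on $H_1$. Take a characteristic finite cover $F_2$ of $F$ that covers
$F_1$. Then $f$ has a lift $f_2$ to $F_2$, and $g$ has a lift $g_2$. The maps $g_2$ and $f_2^k$ differ by an element of the finite deck group, which
they normalize, so $g_2^j=f_2^{kj}$ for some $j\ge1$. The map $H_1(F_2;\BC)\to H_1(F_1;\BC)$ is onto. Hence $f_2$ has spectral radius at least $|\mu|^{1/k}$.
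It follows that $r(f^k)=r(f)^k$, and that allowing disconnected covers does not change $r(f)$.

If $f$ is pseudo-Anosov, the lower bound now follows from Theorem~\ref{thm.roots}(a) by letting $n\to\infty$. If $\lambda(f)=1$, it holds because
$f_*$ has determinant $\pm1$ on $H_1(F)$.

In the remaining case, replace $f$ by a power that preserves a subsurface $F_0$ on which it is pseudo-Anosov with stretch factor
$\lambda(f)$. Let $F_0'$ be a connected finite cover of $F_0$ on which a lift of $f|_{F_0}$ has an eigenvalue $\mu$ with $|\mu|>1$. By Scott's theorem~\cite{Scott}, $F_0'$ embeds in a finite
cover of $F$. Take a characteristic finite cover $F_2$ of $F$ above that one, and a component $F_0''$ of the preimage of $F_0$ that covers $F_0'$.

Some power $f^k$ has a lift to $F_2$ that preserves $F_0''$ and covers the $k$-th power of the given map of $F_0'$. So it has the eigenvalue $\mu^k$ on
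$H_1(F_0'';\BC)$. The kernel of $H_1(F_0'';\BC)\to H_1(F_2;\BC)$ lies in the span of the boundary classes, on which all eigenvalues are roots of unity. Hence
$\mu^k$ is an eigenvalue on $H_1(F_2;\BC)$, and $r(f)\ge|\mu|$. Since $|\mu|$ can be taken arbitrarily close to $r(f|_{F_0})\ge\lambda(f)^{1/2}$, the theorem follows.
\end{proof}

\begin{proof}(of Theorem~\ref{thm.free})
Represent $\varphi$ by a relative train track map $f$ of a finite graph $X$~\cite{BH}. Then $\lambda(\varphi)>1$ is the largest
Perron--Frobenius eigenvalue of a stratum. The upper bound holds because the transition matrix of a lift of $f$ has the same spectral radius as that of $f$.

Let $\calD$ be the transition graph of a stratum with eigenvalue $\lambda(\varphi)$, and let $\Gamma$ be the fundamental group of the mapping torus.
The suspension flow provides labels $\theta$. A closed path $p$ of length $m$ determines a fixed point of $f^m$, whose orbit is represented by $\theta(p)$. It also determines a
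sign $\epsilon(p)$, which records whether $f^m$ preserves the orientation of the corresponding edge and is invariant under rotation of $p$. Distinct paths give distinct
fixed points, apart from a bounded number of paths that give vertices.

Only finitely many points of $X$ are endpoints of indivisible periodic Nielsen paths~\cite[Lem.~2.12]{FH}. Hence all but a bounded number of our fixed points are alone in their
fixed point classes. A conjugacy class of $\Gamma$ comes from at most one $f$-orbit of fixed point classes of $f^m$~\cite{Jiang}.
Thus Proposition~\ref{prop.orbit} applies, with $\rho$ trivial and with $c_m(\gamma)$ the sum of the $\epsilon(p)$ over the closed paths of length $m$ such that $\theta(p)\in\gamma$.

The strata give an invariant filtration of the twisted cellular chains $C_1(X;\beta)$. The trace of $f^m$ on the graded piece of our stratum is
$\sum_\gamma c_m(\gamma)\chi_\beta(\gamma)$. As in~\eqref{eq.mu}, we obtain a lift of $f$ to a finite cover $X'$ that has an eigenvalue of modulus at least
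$n^{-C/n}\lambda(\varphi)^{1/2}$ on $C_1(X';\BC)$.

The quotient $C_1/H_1$ embeds in $C_0$, where all eigenvalues have modulus at most one because $f$ maps vertices to vertices. For large $n$ our
eigenvalue therefore occurs on $H_1(X';\BC)$. Disconnected covers are handled as in the previous proof, and we let $n\to\infty$.
\end{proof}

\section{Examples, continued}

We close with two examples of Theorem~\ref{thm.main}, one in which the base manifold already sees all of the entropy and one in which it sees none.

\subsection{The knot $4_1$}

The complement of $4_1$ fibers with fiber a once-punctured torus and monodromy
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Here $\Delta(M,t)=t^2-3t+1$, and its larger root is the stretch factor. Thus
\[
r(f)=\lambda(f)=\frac{3+\sqrt5}{2},
\]
and the upper bound in~\eqref{eq.main} is attained.

\subsection{Maps that act trivially on homology}

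Let $a$ and $b$ be separating curves that fill a closed surface of genus $g\ge2$ and have geometric intersection number $k$. Let $f=T_aT_b^{-1}$, where $T_a$ and $T_b$ are the Dehn twists. By
Thurston's construction~\cite{Thurston}, $f$ is pseudo-Anosov and its stretch factor satisfies $\lambda+\lambda^{-1}=k^2+2$. Both twists act trivially on homology, so
$\Delta(M,t)=(t-1)^{2g}$ for every such pair of curves. Theorem~\ref{thm.main} gives
\[
k<\frac{k+\sqrt{k^2+4}}{2}\le r(f)<k^2+2 .
\]
In particular, some finite cover of $M$ has an Alexander polynomial with a root of modulus greater than $k$.

\end{document}
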